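\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Fqt}{\mathbf{F}_q^{\times}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\demi}{{\textstyle\frac12}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,#1)}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Reel}{Re}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
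\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The second moment of twisted Hecke $L$-functions]
{The second moment of twisted Hecke $L$-functions\\ and the unipotent class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the twists of a fixed cusp form by the primitive Dirichlet
characters modulo a prime $q$, and evaluate the twisted second moment of
their $L$-functions with an error term $q^{-11/236+\eps}$, in particular
$O(q^{-1/22})$. The result is unconditional, and holds for holomorphic and
Maa{\ss} forms of any level. The exponent was $1/144$ in the memoir of
Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c and Sawin, and $1/90$ in
recent work of Blomer and Pascadi.

The improvement comes from a new bound for bilinear forms with Kloosterman
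sums, which saves $q^{-11/168}$ when both variables have length $q^{1/2}$.
Its proof uses no algebraic geometry. It reduces the problem to the mean
square of a matrix coefficient of $\PGL_2(\Fq)$ on a single conjugacy class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The family and its second moment}

Much of what is known about central values in a family of $L$-functions is
derived from an asymptotic formula for a twisted second moment. The size of
the error term matters, since it determines how long a mollifier or a
resonator may be. We are concerned with this error term for the family of
character twists of a cusp form.

Throughout, $f$ and $g$ are fixed primitive cusp forms, holomorphic or
Maa{\ss} and possibly equal, of levels $r$ and $r'$ and with trivial central
character. The modulus $q$ is an odd prime not dividing $rr'$. For positive
integers $\ell,\ell'$ we put
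$$
\mcQ(f,g,s;\ell,\ell')=\frac{1}{q-2}\ \sideset{}{^*}\sum_{\chi\mods q}
L(f\otimes\chi,s)\overline{L(g\otimes\chi,s)}\,
\chi(\ell)\overline{\chi(\ell')},
$$
where $\chi$ runs over the primitive characters.

Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c and Sawin
\cite[Th.~1.18]{Memoir}, building on \cite{BM,BFKMM,KMS}, evaluated this
moment near the critical line, for $\ell,\ell'\leq L$, with the error term
\begin{equation}\label{eq-old}
O\bigl(|s|^{O(1)}L^{3/2}q^{-1/144+\eps}\bigr).
\end{equation}
Their theorems on non-vanishing, on the analytic rank and on modular symbols
rest on this formula. For forms of level one, with $s=\demi$ and
$\ell=\ell'=1$, a power saving for arbitrary moduli was later found by
Mili\'cevi\'c, Qin and Wu \cite{MQW} and by Pascadi \cite{Pa}. Blomer and
Pascadi \cite{BP} then obtained $O(q^{-1/90+\eps})$ in that setting. This is
the strongest error term that we know of in the literature, also for prime
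moduli.

\subsection{The moment estimate}

Our main result is the following.

\begin{theorem}\label{th-main}
Let $1\leq \ell,\ell'\leq L\leq q^{1/13}$ with
$(\ell,\ell')=(\ell\ell',qrr')=1$, and let $|\Reel s-\demi|\leq 1/\log q$.
For any $\eps>0$ and $q$ large, we have
$$
\mcQ(f,g,s;\ell,\ell')=\MT(f,g,s;\ell,\ell')+
O_{f,g,\eps}\Bigl(|s|^{B}q^{\eps}
\bigl(L^{51/118}q^{-11/236}+L^{3/5}q^{-1/20}\bigr)\Bigr),
$$
where $B$ depends only on $\eps$, and the main term is the diagonal
contribution \eqref{eq-mt}.
\end{theorem}

The most important special case is the pure second moment.

\begin{corollary}\label{cor-pure}
Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of $f$, and let $c_f$
be the residue of $\sum\lambda_f(n)^2n^{-z}$ at $z=1$. There is a constant
$\beta_f$ such that
$$
\frac{1}{q-2}\ \sideset{}{^*}\sum_{\chi\mods q}|L(f\otimes\chi,\demi)|^2
=2c_f\log q+\beta_f+O_{f,\eps}(q^{-11/236+\eps}).
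$$
\end{corollary}

\begin{remark}
(1) We have $1/22<11/236<1/21$. For comparison, the exponent obtained in
\cite{BFKMM2} for the fourth moment of Dirichlet $L$-functions, where one
can use the factorization of the divisor function, is $1/20$.

(2) In a mollified second moment the error term is multiplied by
$L^{1+\eps}$. Theorem~\ref{th-main} thus allows mollifiers of length
$q^{\lambda}$ for any $\lambda<1/32$, whereas \eqref{eq-old} requires
$\lambda<1/360$. For instance, inserting it in \cite[\S 6.5]{Memoir}
replaces the constant $1443$ by $131$ in the non-vanishing theorem
\cite[Th.~6.1]{Memoir}.

(3) The moment conjectures of \cite{CFKRS} suggest the error term
$O(q^{-1/2+\eps})$ in Corollary~\ref{cor-pure}. We remain far from this.
The natural limit of our argument is the exponent $1/20$, and
Remark~\ref{rm-limit} explains why we fall slightly short of it. Unlike
\cite{MQW,Pa,BP}, we treat prime moduli only.
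\end{remark}

\subsection{Bilinear forms with Kloosterman sums}

We write
$$
\Kl_2(n;q)=\frac{1}{q^{1/2}}\sum_{z\in\Fqt}e\Bigl(\frac{z+n\bar z}{q}\Bigr).
$$
The new ingredient in Theorem~\ref{th-main} is the next estimate.

\begin{theorem}\label{th-bilinear}
Let $(a,q)=1$ and $1\leq M,N<q$, and put $Y=\max(1,MN/q)$. For any complex
sequences $\alpha=(\alpha_m)_{m\leq M}$ and $\beta=(\beta_n)_{n\leq N}$ and
any $\eps>0$, we have
\begin{multline*}
\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_n\Kl_2(amn;q)\\
\ll_\eps q^{1/2+\eps}\|\alpha\|_2\|\beta\|_2
\Bigl(\Bigl(\frac{M+N}{q}\Bigr)^{1/2}
+\Bigl(\frac{Y^{17}}{q^{11}}\Bigr)^{1/168}
+\Bigl(\frac{Y^2}{q}\Bigr)^{1/12}\Bigr).
\end{multline*}
\end{theorem}

\begin{remark}
(1) For $M=N=q^{1/2}$ the saving over the trivial bound is $q^{-11/168}$,
and $11/168>1/16$. The saving is $q^{-1/64}$ in the work of Kowalski, Michel
and Sawin \cite{KMS}, and $q^{-1/32}$ in \cite{BP}. For $M=N$ our bound stays
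non-trivial up to $N=q^{3/4-\eps}$, compared with $q^{7/12-\eps}$ in
\cite[Th.~1.1]{BP}. Both features are used in the proof of
Theorem~\ref{th-main}.

(2) The interpretation of these bilinear forms through the action of
$\SL_2(\Fq)$ on the projective line is due to Shkredov \cite{Sh}, following
work of Bourgain \cite{Bo} on modular hyperbolas, and it was developed in
\cite{Pa,BP}. Our contribution is the passage to the unipotent conjugacy
class, together with the analysis of the counting problem to which it leads.
\end{remark}

\subsection*{Outline of the paper}

Section~\ref{sec-prelim} recalls the facts about cusp forms that we quote
from \cite{Memoir}, and proves two counting lemmas.
Section~\ref{sec-bilinear} contains the proof of Theorem~\ref{th-bilinear},
preceded by a sketch. It does not involve automorphic forms. In
Section~\ref{sec-moment} we deduce Theorem~\ref{th-main} and
Corollary~\ref{cor-pure}, along the lines of \cite[Ch.~5]{Memoir}.

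\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and conventions}

We write $e(z)=e^{2\pi iz}$, and $\bar n$ for the inverse of an integer $n$
modulo $q$. The letter $\eps$ denotes a small positive number, not always the
same. A \emph{test function} is a smooth function $W$ supported in $[1/2,2]$
with $W^{(j)}\ll_j\Omega^j$ for all $j\geq0$ and some $\Omega\geq1$. As in
\cite[\S 2.1]{Memoir}, implied constants in statements involving test
functions may depend polynomially on $\Omega$. They may always depend on $f$,
$g$ and $\eps$.

\subsection{Twisted Hecke $L$-functions}

Put $\theta=7/64$. The bound of Kim and Sarnak and the Rankin--Selberg method
give
\begin{equation}\label{eq-coeff}
\lambda_f(n)\ll n^{\theta+\eps},\qquad\qquad
\sum_{n\leq x}|\lambda_f(n)|^2\ll x,
\end{equation}
and likewise for $g$ (see \cite[\S 2.3.5]{Memoir}). The Hecke eigenvalues are
real. For $\chi$ primitive modulo $q$, the function
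$$
\Lambda(f\otimes\chi,s)=(q^2r)^{s/2}L_\infty(f\otimes\chi,s)L(f\otimes\chi,s)
$$
is entire, and its archimedean factor depends on $\chi$ only through
$\chi(-1)$. Let $r_1=r/(r,r')$ and $r_2=r'/(r,r')$. Let $\varsigma=-1$ if
exactly one of $f$ and $g$ is a Maa{\ss} form, and $\varsigma=1$ otherwise.
By \cite[Lemma~2.1]{Memoir}, we have
\begin{equation}\label{eq-fe}
\Lambda(f\otimes\chi,s_1)\Lambda(g\otimes\bar\chi,s_2)
=\eps(f)\eps(g)\chi(\varsigma r_1\bar r_2)\,
\Lambda(f\otimes\bar\chi,1-s_1)\Lambda(g\otimes\chi,1-s_2),
\end{equation}
where $\eps(f)$ and $\eps(g)$ are the root numbers.

We use the Voronoi formula in the following form
\cite[Cor.~2.22 and Lemma~2.23]{Memoir}.

\begin{lemma}\label{lm-voronoi}
Let $W$ be a test function, $N\geq1$, $N^*=q^2r'/N$ and $(b,q)=1$. Then
\begin{multline*}
\sum_{n\equiv b\mods q}\lambda_g(n)W\Bigl(\frac nN\Bigr)
=\frac1q\sum_{n\geq 1}\lambda_g(n)W\Bigl(\frac nN\Bigr)\\
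+\Bigl(\frac{N}{qN^*}\Bigr)^{1/2}\sum_{\pm}\sum_{n\geq1}\lambda_g(n)
\widetilde W_\pm\Bigl(\frac{n}{N^*}\Bigr)\Kl_2(\pm b\overline{r'}n;q),
\end{multline*}
where the functions $\widetilde W_\pm$ depend only on $W$ and $g$, and
$\widetilde W_\pm(y)\ll_j y^{-1/4}(1+y)^{-j}$ for all $j\geq0$.
\end{lemma}

\subsection{Shifted convolution sums}

For test functions $W_1,W_2$, positive integers $\ell_1,\ell_2$ and either
choice of sign, let
\begin{equation}\label{eq-E}
E(M,N)=\frac{1}{(MN)^{1/2}}
\sum_{\substack{\ell_1m\equiv\pm\ell_2n\mods q\\ \ell_1m\neq\ell_2n}}
\lambda_f(m)\lambda_g(n)W_1\Bigl(\frac mM\Bigr)W_2\Bigl(\frac nN\Bigr).
\end{equation}
The following bound originates in the work of Blomer and Mili\'cevi\'c
\cite{BM}. We quote it in the form given in \cite[\S 5.5]{Memoir}.

\begin{proposition}\label{pr-shifted}
Let $\ell_1,\ell_2\leq L\leq q^{1/2}$ be coprime, and let $1\leq M\leq N$
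with $MN\leq q^{2+\eps}$. Then
$$
E(M,N)\ll q^{\eps}L^{3/2}\Bigl(\Bigl(\frac{N}{qM}\Bigr)^{1/4}
+\Bigl(\frac{N}{qM}\Bigr)^{1/2}+L^{\theta}q^{\theta-1/2}\Bigr).
$$
\end{proposition}

When $r=r'$ we need this only for $\ell_1\ell_2$ coprime to the level, in
which case it is immediate from \cite[Prop.~2.26]{Memoir}. When $r\neq r'$,
the integers $\ell_i$ also carry the factors $r_1$ and $r_2$, as they do in
\cite[\S 5.3]{Memoir}.

\subsection{Two counting lemmas}

The first lemma is a familiar application of Dirichlet's approximation
theorem (compare \cite{HB1,CG}).

\begin{lemma}\label{lm-hyperbola}
Let $1\leq H,K\leq q$, $a\in\Fqt$ and $z\in\Fq$. The congruence
$k(z+h)\equiv a\mods q$ has $\ll q^{\eps}(1+K(H/q)^{1/2})$ solutions in
integers $|h|\leq H$, $|k|\leq K$.
\end{lemma}

\begin{proof}
There are integers $1\leq v\leq (q/H)^{1/2}$ and $|u|\leq (qH)^{1/2}$ with
$vz\equiv u\mods q$. For any solution, the integer $k(u+vh)$ is congruent to
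$av$, hence non-zero, and has absolute value at most $2K(qH)^{1/2}$. It
therefore takes $O(1+K(H/q)^{1/2})$ values. By the divisor bound, each value
comes from $O(q^\eps)$ pairs $(h,k)$.
\end{proof}

The second lemma is a weighted form of a result of Banks and Shparlinski
\cite{BS} on the multiplicative energy of an interval and an arbitrary set.
The method is that of Heath-Brown \cite{HB2}. We include a proof, since we
need the weights.

\begin{lemma}\label{lm-energy}
Let $\tau\colon\Fqt\to[0,\infty)$ be of the form
$\tau=\sum_\chi\hat\tau(\chi)\chi$ with $\hat\tau(\chi)\geq0$ for all
characters $\chi$ of $\Fqt$. Suppose that $\tau(1)\leq D$ and
$\sum_\xi\tau(\xi)\leq\Phi D$. Then, for $1\leq H<q$, we have
$$
\sum_{0<|t|,|t'|\leq H}\tau(t\overline{t'})\ll
q^{\eps}DH\Bigl(1+\frac{\Phi H}{q}+\frac{\Phi^{3/4}}{q^{1/4}}\Bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $D=1$. For $Z\geq1$, let $J(Z)$ be the sum of
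$\tau(t\overline{t'})$ over the integers $|t|,|t'|\leq Z$ coprime to $q$.

For $\xi\in\Fqt$, the lattice $\{(t,t')\in\Zz^2: t\equiv\xi t'\mods q\}$ has
determinant $q$. Its first minimum $m(\xi)$ for the supremum norm is at most
$q^{1/2}$, so both coordinates of a shortest vector are coprime to $q$. The
lattice has $O(Z^2/q+Z/m(\xi))$ non-zero points in $[-Z,Z]^2$. Hence
\begin{equation}\label{eq-J1}
J(Z)\ll \frac{\Phi Z^2}{q}+Z\Sigma,\qquad\text{where}\qquad
\Sigma=\sum_{\xi\in\Fqt}\frac{\tau(\xi)}{m(\xi)}.
\end{equation}
In the other direction, the sum of $\tau(\xi)$ over $m(\xi)\leq Z$ is at most
$\min(\Phi,J(Z))$. A dyadic subdivision gives
\begin{equation}\label{eq-J2}
\Sigma\ll q^{\eps}\sup_{1\leq Z\leq 2q^{1/2}}\frac{\min(\Phi,J(Z))}{Z}.
\end{equation}

Now $J(Z)=\sum_\chi\hat\tau(\chi)|S(\chi)|^2$ with
$S(\chi)=\sum_{|t|\leq Z}\chi(t)$, and $\sum_\chi\hat\tau(\chi)=\tau(1)\leq1$.
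For $Z\leq 2q^{1/2}$, the Cauchy--Schwarz inequality, the divisor bound and
\eqref{eq-J1} yield
$$
J(Z)^2\leq\sum_\chi\hat\tau(\chi)|S(\chi)|^4
=\sum_{t_1,\dots,t_4}\tau(t_1t_2\overline{t_3t_4})
\ll q^\eps J(Z^2)\ll q^{\eps}\Bigl(\frac{\Phi Z^4}{q}+Z^2\Sigma\Bigr).
$$
Since $\min(\Phi/Z,Z(\Phi/q)^{1/2})\leq\Phi^{3/4}q^{-1/4}$, we deduce from
\eqref{eq-J2} that $\Sigma\ll q^\eps(\Phi^{3/4}q^{-1/4}+\Sigma^{1/2})$. Thus
$\Sigma\ll q^\eps(1+\Phi^{3/4}q^{-1/4})$, and \eqref{eq-J1} with $Z=H$
finishes the proof.
\end{proof}

\section{Proof of the bilinear estimate}\label{sec-bilinear}

\subsection{Sketch of the argument}

Suppose that $M=N$, and put $H\approx q/M$. The normalized bilinear form is
controlled by the norm $\delta$ of an operator $A=VU$, where $U$ and $V$ are
averages over $H$ upper and $H$ lower triangular unipotent matrices. We have
$\delta^3=\|AA^*A\|$, and $AA^*A$ is an average of operators $\gamma U$, where
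$\gamma$ runs over about $H^3$ words.

The trace method would multiply this operator by its adjoint and expand,
producing $\gamma UU^*\gamma'^{-1}$ with two independent words. We apply the
Cauchy--Schwarz inequality instead, so that $\gamma'=\gamma$. Only about $H^4$
group elements remain, but all of them are unipotent. The unipotent class has
$q^2-1$ elements, and on this class a matrix coefficient already has mean
square $O(1/q)$, as it does on the whole group. If our $H^4$ elements were
distinct, we would get $\delta^{12}\ll q/H^4$.

It remains to count coincidences. Two unipotent elements agree if they have
the same fixed point and the same parameter. The first condition is
controlled by $\delta$ itself, and the second by Lemma~\ref{lm-energy}. This
gives an inequality with $\delta$ on both sides, which we solve.

\subsection{Reduction to an operator norm}

The group $\PGL_2(\Fq)$ acts unitarily on functions on $\Pp^1(\Fq)$, with the
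counting measure, by $\pi(\gamma)F(z)=F(\gamma^{-1}z)$. Let $\mcH$ be the
subspace of functions with sum zero. It has dimension $q$, and it is
irreducible even under $\SL_2(\Fq)$, which acts doubly transitively. We fix
$a\in\Fqt$ and put
$$
x(h)=\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad
y(k)=\begin{pmatrix}1&0\\ \bar ak&1\end{pmatrix}.
$$
For positive integers $H$ and $K$, we define
$$
U=\frac1H\sum_{0\leq h<H}\pi(x(h)),\qquad
V=\frac1K\sum_{0\leq k<K}\pi(y(k)),\qquad A=VU.
$$
All operator norms below are taken on $\mcH$.

\begin{proposition}\label{pr-norm}
Suppose that $K\leq H$ and $X=HK\leq q/4$. Then $\delta=\|A\|$ satisfies
$$
\delta\ll q^{\eps}\Bigl(\frac{1}{K^{1/2}}
+\Bigl(\frac{q^6}{X^{17}}\Bigr)^{1/168}
+\Bigl(\frac{q}{X^2}\Bigr)^{1/12}\Bigr).
$$
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{th-bilinear}]
For $m,n\in\Fqt$, let
$$
\psi_m(z)=q^{-1/2}e\Bigl(\frac{mz}{q}\Bigr)\quad(z\neq\infty),\qquad\quad
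\psi'_n(z)=q^{-1/2}e\Bigl(-\frac{an\bar z}{q}\Bigr)\quad(z\neq0),
$$
with $\overline{\infty}=0$ and $\psi_m(\infty)=\psi'_n(0)=0$. These are two
orthonormal systems in $\mcH$, and
\begin{gather*}
\pi(x(h))\psi_m=e(-mh/q)\psi_m,\qquad \pi(y(k))\psi'_n=e(nk/q)\psi'_n,\\
\langle\psi_m,\psi'_n\rangle=q^{-1/2}\Kl_2(amn;q).
\end{gather*}
The bilinear form is therefore $q^{1/2}\langle F,G\rangle$, with
$F=\sum\alpha_m\psi_m$ and $G=\sum\overline{\beta_n}\psi'_n$.

By symmetry we may suppose that $M\leq N$. We may also suppose that
$MN\geq q$. Otherwise we extend the sequences by zero, replacing $M$ by $q/N$
if $N\geq q^{1/2}$, and both lengths by $q^{1/2}$ if $N<q^{1/2}$; this changes
the asserted bound by a constant factor at most. If $N>q/2$, the bound
$|\langle F,G\rangle|\leq\|\alpha\|_2\|\beta\|_2$ suffices.

In the remaining case we take $H=\lfloor q/(2M)\rfloor$ and
$K=\lfloor q/(2N)\rfloor$, so that $1\leq K\leq H$ and
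$q/(16Y)\leq HK\leq q/4$. For $1\leq m\leq M$, the eigenvalue of $U$ on
$\psi_m$ has modulus
$$
\frac{\sin(\pi Hm/q)}{H\sin(\pi m/q)}\geq\frac12,
$$
and the same lower bound holds for $V^*$ on $\psi'_n$ when $1\leq n\leq N$.
Thus $F=UF_1$ and $G=V^*G_1$, where $F_1,G_1\in\mcH$ have norms at most
$2\|\alpha\|_2$ and $2\|\beta\|_2$. It follows that
$$
|\langle F,G\rangle|=|\langle AF_1,G_1\rangle|\leq
4\delta\|\alpha\|_2\|\beta\|_2,
$$
and Proposition~\ref{pr-norm} gives the result.
\end{proof}

The rest of this section is the proof of Proposition~\ref{pr-norm}.

\subsection{Matrix coefficients on the unipotent class}

Let $\mcU$ be the set of non-trivial unipotent elements of $\PGL_2(\Fq)$. It
is a single conjugacy class, with $q^2-1$ elements.

\begin{lemma}\label{lm-class}
For every unit vector $F\in\mcH$, we have
$$
\sum_{u\in\mcU}|\langle\pi(u)F,F\rangle|^2\leq 2q.
$$
\end{lemma}

\begin{proof}
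Let the group act by conjugation on $\mathrm{End}(\mcH)$, equipped with the
Hilbert--Schmidt inner product, and let $\Pi$ be the orthogonal projection on
the line spanned by $F$. Then $\Pi$ has norm one, and our sum is
$\langle T\Pi,\Pi\rangle$, where $T$ is the operator by which
$\sum_{u\in\mcU}u$ acts.

By Schur's lemma, $T$ acts on an irreducible constituent $\sigma$ by the
scalar $(q^2-1)\chi_\sigma(u)/\dim\sigma$. The irreducible representations of
$\PGL_2(\Fq)$ of dimension greater than one have dimension $q+1$, $q$ or
$q-1$, and their characters take the values $1$, $0$ or $-1$ on $\mcU$,
respectively (see \cite[\S 5.2]{FH}). For these the scalar is at most $q-1$.
The one-dimensional representations are trivial on $\SL_2(\Fq)$, so in
$\mathrm{End}(\mcH)$ they account only for the scalar operators. The
component of $\Pi$ along the scalars is $q^{-1}\mathrm{Id}$, whose squared
norm is $1/q$. Hence
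$\langle T\Pi,\Pi\rangle\leq (q^2-1)/q+q-1\leq 2q$.
\end{proof}

\subsection{Passing to the unipotent class}

Let $\omega_H(h)=(H-|h|)/H^2$ for $|h|<H$. These weights have sum $1$ and are
at most $1/H$. We have
$$
P=UU^*=\sum_{|h|<H}\omega_H(h)\pi(x(h)),\qquad
Q=V^*V=\sum_{|k|<K}\omega_K(k)\pi(y(k)).
$$
Let $P'=P-H^{-1}\mathrm{Id}$ and $Q'=Q-K^{-1}\mathrm{Id}$ be the same sums
without the terms $h=0$ and $k=0$. All these operators are contractions.

The operator $AA^*A=VPQU$ has norm $\delta^3$. Since $Q$ commutes with $V$,
and $P'$ with $U$, we have
$$
VPQU-VP'Q'U=H^{-1}QA+K^{-1}AP',
$$
which has norm at most $2\delta/K$. If $\delta^2<4/K$ there is nothing to
prove. We may therefore assume that $\|VP'Q'U\|\geq\delta^3/2$.

We expand
$$
VP'Q'=\sum_w p(w)\pi(\gamma_w),\qquad \gamma_w=y(k_2)x(h)y(k_1),
$$
where $w=(k_1,h,k_2)$ runs over the triples of integers with
$$
0<|k_1|<K,\qquad 0<|h|<H,\qquad 0\leq k_2<K.
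$$
The weights satisfy
\begin{equation}\label{eq-p}
0\leq p(w)\leq D:=\frac{1}{HK^2},\qquad\qquad \sum_wp(w)\leq1.
\end{equation}
Taking adjoints, we find a unit vector $F\in\mcH$ such that
\begin{align*}
\frac{\delta^6}{4}\leq\Bigl\|\sum_wp(w)U^*\pi(\gamma_w)^{-1}F\Bigr\|^2
&\leq\sum_wp(w)\bigl\|U^*\pi(\gamma_w)^{-1}F\bigr\|^2\\
&=\sum_wp(w)\sum_{|t|<H}\omega_H(t)
\bigl\langle\pi(\gamma_wx(t)\gamma_w^{-1})F,F\bigr\rangle.
\end{align*}
The terms with $t=0$ contribute at most $1/H$. In all other terms the element
$\gamma_wx(t)\gamma_w^{-1}$ lies in $\mcU$. For $u\in\mcU$, let $\nu(u)$ be
the sum of $p(w)\omega_H(t)$ over the pairs $(w,t)$ with
$\gamma_wx(t)\gamma_w^{-1}=u$. The Cauchy--Schwarz inequality and
Lemma~\ref{lm-class} give
\begin{equation}\label{eq-key}
\delta^{12}\ll\frac{1}{H^2}+q\sum_{u\in\mcU}\nu(u)^2.
\end{equation}

\subsection{Counting coincidences}

If $\gamma\in\SL_2(\Fq)$ has first column $v$, then $\gamma x(t)\gamma^{-1}$
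is the linear map $v_0\mapsto v_0+t\det(v,v_0)v$. The maps attached to $(v,t)$
and $(v',t')$, with $tt'\neq0$, define the same element of $\mcU$ if and only
if $v'=\rho v$ and $t=\rho^2t'$ for some $\rho\in\Fqt$.

For a non-zero vector $v\in\Fq^2$, let $\mu(v)$ be the sum of $p(w)$ over those
$w$ for which $\gamma_w$ has first column $v$. Define
$$
\tau(\xi)=\sum_{\rho^2=\xi}\ \sum_{v}\mu(v)\mu(\rho v)\qquad(\xi\in\Fqt).
$$
Then
\begin{equation}\label{eq-nu}
\sum_{u\in\mcU}\nu(u)^2\leq\frac{1}{H^2}\sum_{0<|t|,|t'|<H}\tau(t\overline{t'}).
\end{equation}
The function $\tau$ is non-negative, and so are its Fourier coefficients,
because
$$
\sum_\xi\tau(\xi)\bar\chi(\xi)=\frac{1}{q-1}\sum_v
\Bigl|\sum_{\rho\in\Fqt}\mu(\rho v)\bar\chi(\rho)^2\Bigr|^2.
$$
The next lemma supplies the two remaining inputs of Lemma~\ref{lm-energy}.

\begin{lemma}\label{lm-tau}
Let
$$
R=1+K\Bigl(\frac Hq\Bigr)^{1/2},\qquad\qquad \Phi=\frac{HK^2}{q}+\delta^2KR.
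$$
Then $\tau(1)\ll q^\eps D$ and $\sum_\xi\tau(\xi)\ll q^\eps\Phi D$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $\tau(1)\leq2\sum_v\mu(v)^2$. The first
column of $\gamma_w$ is
$$
\bigl(c,\ \bar a(k_1+k_2c)\bigr),\qquad\text{where } c=1+\bar ahk_1.
$$
Since $0<|hk_1|<q/4$, the value of $c$ determines the integer $hk_1$, and
leaves $O(q^\eps)$ choices for $(h,k_1)$. If $c\neq0$, the second coordinate
then determines $k_2$, so that $\mu(v)\ll q^\eps D$. By \eqref{eq-p}, these
vectors contribute $O(q^\eps D)$ to $\sum_v\mu(v)^2$. The vectors with $c=0$
have total mass $O(q^\eps KD)$, and contribute $O(q^\eps K^2D^2)$. As
$K^2D\leq1$, the first bound follows.

For the second bound, we collect the vectors $v$ according to the line that
they span. This gives
$$
\sum_\xi\tau(\xi)=\sum_{z\in\Pp^1(\Fq)}
\Bigl(\sum_{\gamma_w\infty=z}p(w)\Bigr)^2=\|VP'Q'\mathbf 1_\infty\|^2,
$$
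where $\mathbf 1_\infty$ is the indicator function of the point $\infty$. Put
$\phi=U^*Q'\mathbf 1_\infty$. Our operators preserve non-negativity, so that
pointwise
$$
0\leq VP'Q'\mathbf 1_\infty\leq VPQ'\mathbf 1_\infty=A\phi .
$$
The function $\phi$ is non-negative and has sum at most $1$. The operator $A$
fixes the constants and preserves $\mcH$. Hence
$$
\|A\phi\|^2\leq\frac{1}{q+1}+\delta^2\|\phi\|^2\leq\frac1q+\delta^2\max_z\phi(z).
$$
Finally $y(k)\infty=a\bar k$ for $k\neq0$. Thus $\phi(\infty)=0$, and for
$z\in\Fq$ we have
$$
\phi(z)\leq\frac{1}{HK}\bigl|\{0\leq h<H,\ 0<|k|<K:\ a\bar k-h\equiv z\mods q\}\bigr|
\ll \frac{q^\eps R}{HK}
$$
by Lemma~\ref{lm-hyperbola}. This is enough, since
$\Phi D=1/q+\delta^2R/(HK)$.
\end{proof}

\subsection{End of the proof}

We combine \eqref{eq-key} and \eqref{eq-nu} with Lemmas~\ref{lm-energy}
and~\ref{lm-tau}. Since $D/H=X^{-2}$ and $H^{-2}=K^2X^{-2}\leq qX^{-2}$, we
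obtain
\begin{equation}\label{eq-boot}
\delta^{12}\ll\frac{q^{1+\eps}}{X^2}
\Bigl(1+\frac{\Phi H}{q}+\frac{\Phi^{3/4}}{q^{1/4}}\Bigr).
\end{equation}
From $K\leq X^{1/2}$ we get
$$
R\leq1+\frac{X^{3/4}}{q^{1/2}},\qquad
\Phi\leq\frac{X^{3/2}}{q}+\delta^2X^{1/2}R,\qquad
\frac{\Phi H}{q}\leq1+\frac{\delta^2RX}{q}.
$$
Recall also that $\delta\leq 1$.

\smallskip
\textbf{Case 1.} Suppose that $X\leq q^{2/3}$. Then $R\leq2$, $\Phi\ll q^{1/3}$
and $\Phi H\ll q$. Hence \eqref{eq-boot} gives
$\delta\ll q^\eps(q/X^2)^{1/12}$.

\smallskip
\textbf{Case 2.} Suppose that $X>q^{2/3}$, so that $R\ll X^{3/4}q^{-1/2}$. We
may assume that $\delta\geq q^{-1/8}$, since $q^{-1/8}\leq(q/X^2)^{1/12}$. Then
$X^{3/2}/q\leq\delta^2X^{5/4}q^{-1/2}$, and therefore
$$
\frac{\Phi^{3/4}}{q^{1/4}}\ll\frac{\delta^{3/2}X^{15/16}}{q^{5/8}},\qquad\quad
\frac{\Phi H}{q}\ll1+\frac{\delta^2X^{7/4}}{q^{3/2}}
\leq1+\frac{\delta^{3/2}X^{15/16}}{q^{5/8}}.
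$$
Now \eqref{eq-boot} reads
$$
\delta^{12}\ll q^{\eps}\Bigl(\frac{q}{X^2}
+\frac{\delta^{3/2}q^{3/8}}{X^{17/16}}\Bigr).
$$
So either $\delta^{12}\ll q^{1+\eps}X^{-2}$, or
$\delta^{168}\ll q^{6+\eps}X^{-17}$. This proves Proposition~\ref{pr-norm},
and with it Theorem~\ref{th-bilinear}.\qed

\section{Evaluation of the twisted second moment}\label{sec-moment}

We keep the hypotheses of Theorem~\ref{th-main}. Implied constants in this
section may depend polynomially on $|s|$, with a degree depending on $\eps$.

\subsection{The main term}

Let $C=q^2(rr')^{1/2}$. For $\kappa=\pm1$, and any primitive $\chi$ with
$\chi(-1)=\kappa$, we define
\begin{align*}
\mcG_\kappa(s,u)&=L_\infty(f\otimes\chi,s+u)L_\infty(g\otimes\chi,\bar s+u),\\
W_{\kappa,s}(y)&=\frac{1}{2\pi i}\int_{(2)}
\frac{\mcG_\kappa(s,u)}{\mcG_\kappa(s,0)}\,e^{u^2}y^{-u}\frac{du}{u},\\
\eps_\kappa(s)&=\chi(\varsigma)\eps(f)\eps(g)(q^2r)^{1/2-s}(q^2r')^{1/2-\bar s}\,
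\frac{\mcG_\kappa(1-s,0)}{\mcG_\kappa(s,0)}.
\end{align*}
By Stirling's formula, $\eps_\kappa(s)\ll1$, and the quotient in the integral
is $\ll e^{O(|u|)}$ on any fixed line $\Reel u>0$. For coprime positive
integers $\ell_1,\ell_2$, let
\begin{align*}
\mcS_\chi(s;\ell_1,\ell_2)&=\sum_{m,n\geq1}
\frac{\lambda_f(m)\lambda_g(n)}{m^sn^{\bar s}}\chi(\ell_1m)\bar\chi(\ell_2n)
W_{\kappa,s}\Bigl(\frac{mn}{C}\Bigr),\\
\mcD_\kappa(s;\ell_1,\ell_2)&=\sum_{k\geq1}
\frac{\lambda_f(\ell_2k)\lambda_g(\ell_1k)}{(\ell_2k)^s(\ell_1k)^{\bar s}}
W_{\kappa,s}\Bigl(\frac{\ell_1\ell_2k^2}{C}\Bigr).
\end{align*}
The main term of Theorem~\ref{th-main} is
\begin{equation}\label{eq-mt}
\MT(f,g,s;\ell,\ell')=\frac12\sum_{\kappa=\pm1}
\Bigl(\mcD_\kappa(s;\ell,\ell')
+\eps_\kappa(s)\mcD_\kappa(1-s;r_2\ell',r_1\ell)\Bigr).
\end{equation}

\subsection{Separating the diagonal}

We integrate
$\Lambda(f\otimes\chi,s+u)\Lambda(g\otimes\bar\chi,\bar s+u)e^{u^2}/u$ along
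$\Reel u=2$, move the line to $\Reel u=-2$, and apply \eqref{eq-fe}. The
result is the approximate functional equation
$$
L(f\otimes\chi,s)\overline{L(g\otimes\chi,s)}\chi(\ell)\bar\chi(\ell')
=\mcS_\chi(s;\ell,\ell')+\eps_\kappa(s)\mcS_\chi(1-s;r_2\ell',r_1\ell).
$$
The two sums have the same shape. Put
\begin{equation}\label{eq-Delta}
\Delta=\max\Bigl(\Bigl(\frac{L^{102}}{q^{11}}\Bigr)^{1/236},\
\Bigl(\frac{L^{12}}{q}\Bigr)^{1/20}\Bigr),
\end{equation}
so that $q^{-11/236}\leq\Delta\leq q^{-1/260}$. Theorem~\ref{th-main} will
follow if we show that
\begin{equation}\label{eq-goal}
\frac{1}{q-2}\ \sideset{}{^*}\sum_{\chi(-1)=\kappa}\mcS_\chi(s;\ell_1,\ell_2)
=\frac12\mcD_\kappa(s;\ell_1,\ell_2)+O(q^\eps\Delta)
\end{equation}
for $|\Reel s-\demi|\leq1/\log q$ and coprime $\ell_1,\ell_2\ll L$.

For the trivial character, $\mcS_\chi$ is a Mellin integral of
$L(f,s+u)L(g,\bar s+u)$ with the Euler factors at $q$ removed. Moving the
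line to $\Reel u=\eps$ shows that it is $O(q^\eps)$, so we may include this
character in the sum. For $(mn,q)=1$ we have
$$
\frac{2}{q-1}\sum_{\chi(-1)=\kappa}\chi(\ell_1m)\bar\chi(\ell_2n)
=\mathbf 1_{\ell_1m\equiv\ell_2n\mods q}
+\kappa\mathbf 1_{\ell_1m\equiv-\ell_2n\mods q}.
$$
If one of these congruences holds and $q\mid mn$, then $q$ divides both $m$
and $n$. By \eqref{eq-coeff} such terms contribute $O(q^{-1+2\theta+\eps})$,
and we may drop the condition $(mn,q)=1$. The terms with $\ell_1m=\ell_2n$ in
the first congruence give $\mcD_\kappa$; in the second they force $q\mid mn$.
Since $\mcD_\kappa\ll q^{2\theta+\eps}$, the factor $(q-1)/(q-2)$ is harmless.

In the terms with $\ell_1m\neq\ell_2n$, we insert a smooth dyadic partition
of unity $W(m/M)W(n/N)$. Moving the line in the definition of $W_{\kappa,s}$
far to the right shows that the pieces with $MN>q^{2+\eps}$ are negligible.
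In the other $O(\log^2q)$ pieces we move it to $\Reel u=\eps$. This produces
the sums $E(M,N)$ of \eqref{eq-E}, with
$$
W_1(y)=W(y)y^{-s-u},\qquad W_2(y)=W(y)y^{-\bar s-u}.
$$
These are test functions with $\Omega=1+|s|+|u|$, and the factor $e^{u^2}$
absorbs any polynomial dependence on $u$. To prove \eqref{eq-goal}, it is
therefore enough to show that
\begin{equation}\label{eq-goal2}
E(M,N)\ll q^\eps\Delta\qquad\text{for } M,N\geq 1,\ MN\leq q^{2+\eps}.
\end{equation}
Exchanging $f$ and $g$ if necessary, we assume that $M\leq N$. We put
$$
Y=\frac{qM}{N}.
$$

\subsection{Three bounds for the off-diagonal terms}

First, Proposition~\ref{pr-shifted} and the assumption $L\leq q^{1/13}$ give
\begin{equation}\label{eq-b1}
E(M,N)\ll q^\eps\bigl(L^{3/2}Y^{-1/4}+q^{-1/4}\bigr)\qquad\text{if } Y\geq1.
\end{equation}

Secondly, for each $m$ the variable $n$ lies in one residue class modulo $q$.
By \eqref{eq-coeff}, and since $N\leq q^{2+\eps}$, we get
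\begin{equation}\label{eq-b2}
E(M,N)\ll q^{2\theta+\eps}\Bigl(\frac Yq\Bigr)^{1/2}\Bigl(1+\frac Nq\Bigr).
\end{equation}

Thirdly, suppose that $Y\leq q^{1/2}$ and $N\geq q^{1+1/130}$. Then
$N/M\geq q^{1/2}$, so the condition $\ell_1m\neq\ell_2n$ is automatic for $q$
large. Moreover $2M<q$, so $m$ is coprime to $q$. We apply
Lemma~\ref{lm-voronoi} to the sum over $n$. Its first term contributes
$O(1/q)$, because $L(f,s)$ and $L(g,s)$ are entire, and so the smooth sums of
$\lambda_f(m)$ and of $\lambda_g(n)$ are bounded. We are left with two sums of
the form
$$
\frac{1}{(qMN^*)^{1/2}}\sum_{m\leq 2M}\sum_{n\geq1}\alpha_m\beta_n\Kl_2(amn;q),
$$
where $a=\pm\ell_1\overline{\ell_2r'}$ and
$$
\alpha_m=\lambda_f(m)W_1(m/M),\qquad
\beta_n=\lambda_g(n)\widetilde W_{2,\pm}(n/N^*).
$$
By \eqref{eq-coeff} and the bound for $\widetilde W_{2,\pm}$, we have
$\|\alpha\|_2^2\ll M$ and $\|\beta\|_2^2\ll N^*$, and the terms with
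$n>q^{2\eps}N^*$ are negligible. The two lengths are now $\ll q^{2+2\eps}/N$,
hence less than $q$, and their product is $\ll q^{1+2\eps}Y$.
Theorem~\ref{th-bilinear} gives
\begin{equation}\label{eq-b3}
E(M,N)\ll q^\eps\Bigl(\Bigl(\frac qN\Bigr)^{1/2}
+\Bigl(\frac{(1+Y)^{17}}{q^{11}}\Bigr)^{1/168}
+\Bigl(\frac{(1+Y)^2}{q}\Bigr)^{1/12}\Bigr).
\end{equation}

\subsection{Combining the bounds}

Let $Y_0=L^6\Delta^{-4}$, so that $Y_0\geq1$. The definition \eqref{eq-Delta}
says that $L^{102}\leq q^{11}\Delta^{236}$ and $L^{12}\leq q\Delta^{20}$, that
is,
\begin{equation}\label{eq-Y0}
Y_0^{17}\leq q^{11}\Delta^{168},\qquad\qquad Y_0\leq q^{1/2}\Delta^6.
\end{equation}

If $Y\geq Y_0$, then \eqref{eq-goal2} follows from \eqref{eq-b1}.

If $Y<Y_0$ and $N\leq q\Delta^{-2}$, then \eqref{eq-b2} and \eqref{eq-Y0} give
$E(M,N)\ll q^{2\theta-1/4+\eps}\Delta$. This suffices, since $2\theta<1/4$.

If $Y<Y_0$ and $N>q\Delta^{-2}$, then $Y\leq q^{1/2}$ and $N\geq q^{1+1/130}$,
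so \eqref{eq-b3} applies. By \eqref{eq-Y0}, each of its three terms is
$O(\Delta)$.

This establishes \eqref{eq-goal2}, and completes the proof of
Theorem~\ref{th-main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor-pure}]
Take $f=g$, $s=\demi$ and $\ell=\ell'=1$. Then $\eps_\kappa(\demi)=1$, and the
main term \eqref{eq-mt} is
$$
\sum_{\kappa=\pm1}\frac{1}{2\pi i}\int_{(2)}
\frac{\mcG_\kappa(\demi,u)}{\mcG_\kappa(\demi,0)}
\Bigl(\sum_{k\geq1}\frac{\lambda_f(k)^2}{k^{1+2u}}\Bigr)(q^2r)^ue^{u^2}\frac{du}{u}.
$$
By Rankin--Selberg theory \cite[\S 2.3.1]{Memoir}, we may move the line to
$\Reel u=-1/5$, crossing only a double pole at $u=0$. For each $\kappa$ the
residue is $c_f\log q$ plus a constant, and the new integral is
$O(q^{-2/5})$.
\end{proof}

\begin{remark}\label{rm-limit}
The difference between $11/236$ and $1/20$ is due entirely to the term
$\Phi^{3/4}q^{-1/4}$ in Lemma~\ref{lm-energy}. Under the Lindel\"of hypothesis
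for Dirichlet $L$-functions, the sums $S(\chi)$ in the proof of that lemma
are $O(q^\eps Z^{1/2})$ for $\chi$ non-trivial, and this term can be omitted.
The error term of Theorem~\ref{th-main} then becomes $L^{3/5}q^{-1/20+\eps}$.
Unconditionally, Theorem~\ref{th-main} gives this error term as soon as
$L\geq q^{2/99}$, so the loss has no effect on the admissible length of a
mollifier. We have not been able to remove it for smaller $L$.
\end{remark}

\end{document}
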